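# An Iterable Surgery Formula for Twisting and the Stable Four-Genus of Graph Knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Niemi-Colvin computed knot lattice spaces by alternating connected sums with a surgery formula that remembers the dual knot. Here we give a similar formula for the twisting of a fibration and show that the output bounds the topological four-genus. We deduce that every graph knot is either ribbon or has positive stable topological four-genus. For all knots of zero simplicial volume, this answers Livingston's question of whether the stable four-genus is a norm, and it gives a quantitative form of the slice-ribbon conjecture. It also shows that algebraically slice combinations of algebraic knots have unbounded four-genus. Finally, we compute an explicit bound for a sum of two cabled trefoils.

## 1. Introduction

Let $g_4(K)$ be the least genus of a locally flat oriented surface in $B^4$ bounded by $K$. Lower bounds for $g_4$ also bound the smooth four-genus. Livingston [Liv] studied the stable four-genus
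$$g_{st}(K)=\lim_{N\to\infty}\frac{g_4(\#^NK)}{N},$$
which is a seminorm on the concordance group tensored with $\mathbb Q$, and asked whether it is a norm. Levine–Tristram signatures show that it is positive on knots of infinite algebraic order. Gilmer's bound [Gi] handles some further examples, including twist knots [Liv, Il].

However, showing that no multiple of a knot is slice only bounds the genus of those multiples by one, and much less is known about growth. This is so even for *graph knots*, the knots built from the unknot by cabling and connected sums. These are exactly the knots of zero simplicial volume [Go]. They include all sums of iterated torus knots, with any signs. We settle the question for this class.

**Theorem 1.1.** *Let $K$ be a graph knot. Either $K$ is ribbon, or there is $c>0$ such that $g_4(\#^NK)\ge cN$ for all $N\geq 1$. In particular, a graph knot of finite order in the topological concordance group is ribbon.*

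Call a graph knot *reduced* if no connected sum in its construction contains two summands that are mirror images (see Definition 2.1).

**Theorem 1.2.** *For every $b$ there is $c_b>0$ with the following property. If $K$ is a reduced graph knot with $N$ prime summands, each of Seifert genus at most $b$, then $g_4(K)\ge c_bN$.*

Every graph knot is smoothly concordant to a reduced one. So the stable four-genus, smooth or topological, is a norm on the real vector space spanned by the classes of graph knots.

The closest earlier work concerns algebraic knots and goes back to a question of Rudolph [Ru]. Litherland [Lit1] treated torus knots with signatures. Livingston and Melvin [LM] found algebraically slice combinations of algebraic knots, such as
$$L=(T_{2,3})_{2,13}\ \#\ T_{2,15}\ \#\ {-(T_{2,3})_{2,15}}\ \#\ {-T_{2,13}}.$$
Hedden, Kirk and Livingston [HKL] showed that $L$ is not slice, and Conway, Kim and Politarczyk [CKP] extended this to large families. Marchwicka and Politarczyk [MP] found algebraically slice combinations of four-genus two, and proposed that the genus can be arbitrarily large. Since $L$ is reduced, its multiples confirm this.

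**Corollary 1.3.** *Algebraically slice linear combinations of algebraic knots have arbitrarily large topological four-genus.*

On the ribbon side, Miyazaki [Miy] used the theorem of Casson and Gordon on fibered ribbon knots [CG3] to obstruct ribbon disks for sums of iterated torus knots. Agol and Ren [AR] have recently extended that line of work. Those arguments need the knot group to surject onto the group of the disk exterior, which we cannot assume.

Our computation in Section 3 resembles one of Niemi-Colvin [NC]. If a surgery formula returns for the dual knot the same kind of data that it took as input, it can be alternated with connected sums to work outward through a whole plumbing tree. In [NC] the data is a knot lattice space, which computes smooth invariants. To reach the topological category we track instead the Dehn twists in a power of the monodromy. The twisting curves are null-homologous in the fiber, but we can detect them in a two-step nilpotent quotient. A surface of small genus then forces most of the twists to cancel, and we follow the cancellation through the construction of the knot.

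Section 2 gives the background on graph knots and signatures. Section 3 gives the surgery formula and iterates it, and Section 4 confirms that the result bounds the four-genus. Section 5 treats exact cancellation. Section 6 reduces approximate cancellation to the exact case and proves the theorems. Finally, Section 7 works out an example with an explicit constant.

## 2. Topological Background

### 2.1 Forests for graph knots

Write $J_{p,q}$ for the cable of $J$ with winding number $p$. Graph knots are reversible, so the concordance inverse $-J$ is the mirror image, and $-(J_{p,q})=(-J)_{p,-q}$.

A *forest* $G$ will be a finite rooted forest in which each vertex $v$ is labeled by coprime integers $(p_v,q_v)$ with $p_v\ge2$. Let $S_v^-$ be the set of descendants of $v$, and let $S_v=S_v^-\cup\{v\}$. Let $w_v$ be the product of the $p_u$ over the ancestors $u$ of $v$, so that $w_v=1$ at a root. Define
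$$J_v=\mathop{\#}_{u\text{ a child of }v}K_u,\qquad K_v=(J_v)_{p_v,q_v},\qquad K_G=\mathop{\#}_{v\text{ a root}}K_v,$$
where an empty sum is the unknot. Every graph knot is some $K_G$. The *mirror* of a tree is obtained by negating every $q_v$. No tree is its own mirror.

**Definition 2.1.** A forest is *reduced* if every leaf has $p_v<|q_v|$ and no two siblings $u,u'$ have mirror trees $S_u,S_{u'}$. The roots count as siblings. A reduced graph knot is the knot of a reduced forest.

**Lemma 2.2.** *Every graph knot is ribbon or is smoothly concordant to $K_G$ for a nonempty reduced forest $G$.*

*Proof.* A leaf with $|q_v|=1$ represents the unknot and can be deleted. Any other leaf can be relabeled so that $p_v<|q_v|$.

Suppose $G'$ comes from $G$ by deleting the trees of two mirror siblings. Their sum is ribbon. Ribbon concordances are preserved by connected sum. They are also preserved by cabling: make the concordance a product near an arc of the knot, put the twisting of the cable there, and take parallel copies elsewhere. So there is a ribbon concordance from $K_{G'}$ to $K_G$.

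These moves end at a reduced forest. If that forest is empty, the original knot is ribbon. ∎

### 2.2 Signature defects

Let $Y$ be a closed oriented three-manifold and $\rho\colon\pi_1(Y)\to U(d)$ a representation with finite image. The signature defect $\sigma(Y,\rho)$ is additive under disjoint union and satisfies
$$\sigma(\partial W,\rho)=\operatorname{sign}(W)-\tfrac1d\operatorname{sign}_\rho(W)\tag{1}$$
whenever $\rho$ extends with finite image over a compact oriented four-manifold $W$ [APS, CG1]. This also holds for topological $W$, because $\Omega_4^{\rm Top}(B\Gamma)\otimes\mathbb Q=\Omega_4^{\rm Top}\otimes\mathbb Q$ for finite groups $\Gamma$.

Let $\{x\}$ denote the fractional part of $x$, and put
$$B(x)=\{x\}(1-\{x\})=\frac16-\frac1{\pi^2}\sum_{r\ge1}\frac{\cos 2\pi rx}{r^2}.\tag{2}$$
Let $L_k$ be $k$-surgery on the unknot, with $k\neq0$. For $k\alpha\in\mathbb Z$, let $\chi_\alpha$ send the meridian to $e^{2\pi i\alpha}$. By [CG1, Lemma 3.1], $\sigma(L_k,\chi_\alpha)=\operatorname{sgn}(k)-2kB(\alpha)$ when $\alpha\notin\mathbb Z$. So in all cases
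$$|\sigma(L_k,\chi_\alpha)+2kB(\alpha)|\le1.\tag{3}$$

## 3. A Surgery Formula for Twisting

### 3.1 The formula

As in [NC], we have to allow knots outside $S^3$ in order to iterate.

**Definition 3.1.** A *fibered exterior* $(\mathcal E,\phi,\mu)$ consists of a compact oriented three-manifold $\mathcal E$ with torus boundary, a fibration $\phi\colon\mathcal E\to\mathbb R/\mathbb Z$ with possibly disconnected fiber $F$, and a slope $\mu$ with $\phi(\mu)>0$, called the meridian.

Lift the unit vector field on the circle to a field that is constant on $\partial\mathcal E$, with orbits of slope $\mu$. Let $h\colon F\to F$ be its time-one flow. A *twisting* is a rational combination $\Theta=\sum c_i\gamma_i$ of disjoint simple closed curves in $F$ such that, for all sufficiently divisible $n$, the map $h^n$ is isotopic rel boundary to $\prod\tau_{\gamma_i}^{nc_i}$. Here $\tau$ denotes a right-handed Dehn twist.

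**Proposition 3.2.** *Twistings transform as follows.*

1. *(Surgery.) Replace $\mu$ by $\mu'$, which amounts to passing to the dual knot. Write $\mu'/\phi(\mu')-\mu/\phi(\mu)=s\lambda$, where $\lambda$ is the class of a component of $\partial F$. Then $\Theta$ becomes $\Theta-s\,\partial F$.*
2. *(Connected sum.) If $\phi_1(\mu_1)=\phi_2(\mu_2)$, the union of two fibered exteriors along meridional annuli has twisting $\Theta_1+\Theta_2$.*
3. *(Rescaling.) Replace $\phi$ by $k\phi$, with $k\geq1$. The fiber becomes $k$ cyclically permuted copies of $F$, each carrying $\Theta/k$.*

*Proof.* For the first item, add a collar in which the field changes linearly from $\mu/\phi(\mu)$ to $\mu'/\phi(\mu')$. On each annulus of the fiber in this collar, the time-$n$ flow is a shear through $ns$ full turns. The sign is the familiar one: $-1$ surgery on the binding of an open book has $s=-1$ and adds a right-handed twist.

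For the second item, the fibrations and flows match along the annuli, so $h^n=h_1^n\cup h_2^n$. For the third, the new time-$kn$ flow is the old time-$n$ flow. ∎

For a fibered knot in $S^3$, the number $s$ is the reciprocal of the surgery coefficient. The same reciprocal controls the iteration of framings in [NC, Section 9.1].

### 3.2 Iterating the formula

The cabling annulus cuts the exterior of $J_{p,q}$ into the exterior of $J$ and a solid torus. Thus the dual knot of $pq$-surgery on $J_{p,q}$ is the connected sum of the dual knot of $q/p$-surgery on $J$ with a core of a lens space [Go]. We can therefore build $J_{p,q}$ in three steps.

* Rescale the fibration of $J$ by $p$ and do $q/p$-surgery. Here $s=1/q$.
* Take the connected sum with the solid torus, fibered with $|q|$ disks as its fiber. This adds no twisting.
* Undo the $pq$-surgery. Here $s=-1/(pq)$.

The resulting fiber $F$ contains $p$ copies $F_1,\dots,F_p$ of the fiber of $J$. If $\Theta_j$ is the twisting of $J$ on $F_j$, then
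$$\Theta(J_{p,q})=\frac1{pq}\,\partial F+\sum_{j=1}^p\Big(\frac1p\,\Theta_j-\frac1q\,\partial F_j\Big).\tag{4}$$
These coefficients are classical; see [EN, Section 13].

Now let $F$ be the fiber of $K_G$. Give $A=H_1(F;\mathbb Q)$ its intersection form and the action $t=h_*$. Write $\Delta_v$ for the Alexander polynomial of $T_{p_v,q_v}$.

**Proposition 3.3.** *There is an orthogonal $t$-invariant decomposition $A=\bigoplus_vA_v$ in which $A_v$ has characteristic polynomial $\Delta_v(t^{w_v})$. Put $A_S=\bigoplus_{v\in S}A_v$. For each $v$, the surface $F$ contains two cyclically permuted families of subsurfaces:*

* *$w_v$ copies of the fiber of $K_v$, with total homology $A_{S_v}$;*
* *$p_vw_v$ copies of the fiber of $J_v$, with total homology $A_{S_v^-}$.*

*The boundaries of all these subsurfaces form a twisting, with coefficient $1/(p_vq_vw_v)$ on each curve of the first family and $-1/(q_vw_v)$ on each curve of the second. In particular $t$ has finite order.*

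*Proof.* Use induction, Proposition 3.2 and (4). At a cabling step each $F_j$ has connected boundary, so its homology is an orthogonal summand. The orthogonal complement of these summands is equivariantly isomorphic to the homology of the surface obtained by replacing each $F_j$ with a disk. That surface is the fiber of $T_{p,q}$. Rescaling by $k$ replaces $t$ by $t^k$ in a characteristic polynomial. Finally, twists along separating curves act trivially on homology. ∎

### 3.3 The divisor of a forest

For a rational vector space $Z$, let $\mathcal D(Z)$ be the rational vector space generated by symbols $[z]$, for $z\in Z$, subject only to $[0]=0$ and $[-z]=[z]$. This is functorial in $Z$. For a $\mathbb Q$-linear map $\beta\colon Z\to\mathbb R$, put
$$\Big\langle\sum c_z[z],\ \beta\Big\rangle=\sum c_z\,B(\beta(z)).$$

Let $\omega_v=\sum a_i\wedge b_i\in\Lambda^2A$, where $\{a_i,b_i\}$ is a symplectic basis of $A_v$. Let $\omega_S=\sum_{v\in S}\omega_v$.

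**Definition 3.4.** The two *terms* of a vertex $v$ are
$$x_v=\frac{\omega_{S_v}}{w_v},\qquad y_v=\frac{\omega_{S_v^-}}{p_vw_v}.$$
Their *sets* are $S_v$ and $S_v^-$, and their *weights* are $w_v$ and $p_vw_v$. For a set $X$ of vertices, its *divisor* is
$$D_X=\sum_{v\in X}\Big(\frac1{p_vq_v}[x_v]-\frac{p_v}{q_v}[y_v]\Big)\in\mathcal D(\Lambda^2A).$$

Each subsurface in Proposition 3.3 has its own bivector $\sum a_i\wedge b_i$, whose average under $t$ is $x_v$ or $y_v$. So $D_G$ is the twisting of $K_G$ with every curve replaced by the averaged bivector of its subsurface.

## 4. Confirming the Genus Bound

### 4.1 Mapping tori

**Lemma 4.1.** *Fix a closed oriented surface $\widehat F$, disjoint simple closed curves $\gamma_1,\dots,\gamma_m$ in it, and a finite group $\Gamma\subset U(d)$. There is a constant $C$ with the following property. Let $Y$ be the mapping torus of $\prod\tau_{\gamma_j}^{k_j}$, with all $k_j\ne0$. Suppose $\rho\colon\pi_1(Y)\to\Gamma$ sends each $\gamma_j$ to a scalar $e^{2\pi i\alpha_j}$ with $k_j\alpha_j\in\mathbb Z$. Then*
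$$\Big|\sigma(Y,\rho)+2\sum_jk_jB(\alpha_j)\Big|\le C.$$

*Proof.* The manifold $Y$ is obtained from $\widehat F\times S^1$ by $-1/k_j$-surgery on each $\gamma_j$, relative to the surface framing. In $Y$, the original meridian of $\gamma_j$ is homotopic to $\gamma_j^{k_j}$, so $\rho$ kills it. Hence the restriction of $\rho$ to the link exterior extends to a representation $\rho_0\colon\pi_1(\widehat F\times S^1)\to\Gamma$. There are finitely many such representations, so $\sigma(\widehat F\times S^1,\rho_0)$ is bounded.

By a slam-dunk, $-1/k_j$-surgery on $\gamma_j$ is $0$-surgery on $\gamma_j$ together with $k_j$-surgery on its meridian. This gives a cobordism from $(\widehat F\times S^1)\sqcup\bigsqcup_jL_{k_j}$ to $Y$ with $m$ one-handles and $m$ two-handles. The $j$th two-handle is attached along the sum of $\gamma_j$ and the standard generator of $\pi_1(L_{k_j})$. Send that generator to the scalar $e^{-2\pi i\alpha_j}$. Then $\rho_0$ extends over the cobordism, and the extension restricts to $\rho$ on $Y$.

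The ordinary and twisted signatures of the cobordism are at most $m$ and $md$ in absolute value. Now apply (1) and (3). ∎

### 4.2 The obstruction

**Theorem 4.2.** *Suppose $K_G$ bounds a locally flat surface of genus $g$ in $B^4$. Then there are a $t$-invariant subspace $P\subset A$ and a subspace $E\subset\Lambda^2(A/P)$ such that:*

* *(a) the $\mathbb Q[t^{\pm1}]$-module $P/(P\cap P^\perp)$ is generated by $2g$ elements;*
* *(b) $\dim E\le2g$;*
* *(c) $|\langle D_G,\beta\rangle|\le2g$ for every linear $\beta\colon\Lambda^2(A/P)\to\mathbb R$ that vanishes on $E$.*

*Proof.* **The four-manifold.** We use a standard construction; compare [Cha]. The surface $\Sigma$ has a normal bundle [FQ, Section 9.3]. Trivialize it so that $H_1(\Sigma\times\{1\})$ maps to zero in the first homology of the exterior. Along $\Sigma\times S^1$, glue to the exterior the product of a genus $g$ handlebody with $S^1$.

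The result $W$ has boundary $M=S^3_0(K_G)$, Euler characteristic $2g$, and $H_1(W)=\mathbb Z$ generated by the meridian. Over any field $\Bbbk$ we have $H_3(W)=H^1(W,M)=0$, and therefore $\dim H_2(W;\Bbbk)=2g$. As a compact topological manifold, $W$ has the homotopy type of a finite complex.

Let $\widetilde W$ and $W_n$ be the infinite and $n$-fold cyclic covers, with boundaries $\widetilde M$ and $M_n$. Consider Milnor's exact sequence [Mil] over $\Bbbk$:
$$\cdots\to H_i(\widetilde W)\xrightarrow{t^n-1}H_i(\widetilde W)\to H_i(W_n)\to H_{i-1}(\widetilde W)\to\cdots.$$
For $n=1$ it shows that $t-1$ is onto on $H_1(\widetilde W;\Bbbk)$, so this module is finite dimensional. It also gives
$$\dim H_2(\widetilde W;\Bbbk)/(t-1)\le2g.\tag{5}$$
So $H_2(\widetilde W;\Bbbk)$ has rank at most $2g$ over $\Bbbk[t^{\pm1}]$. For fixed $\Bbbk$ it follows that
$$\dim H_2(W_n;\Bbbk)\le2gn+O(1).\tag{6}$$

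Use rational coefficients from now on. We have $\widetilde M=\widehat F\times\mathbb R$, where $\widehat F$ is the capped fiber, so $H_1(\widetilde M)=A$. Put $H=H_1(\widetilde W)$ and $P=\ker(A\to H)$.

**Proof of (a).** The subspace $P$ is the image of $H_2(\widetilde W,\widetilde M)$, which has rank at most $2g$. So it suffices to show that $\partial x\cdot\partial y=0$ in $A$ whenever $x$ is a torsion class and $y$ is any class. This is Milnor's duality argument.

A nonzero polynomial kills $x$. So for any $R$, the class $x$ is a rational combination of the translates $t^kx$ with $k>R$, and also of those with $k<-R$. Choose representatives $x_+$ and $x_-$ of $x$ lying far to either side of a representative of $y$. There is a two-chain $z$ in $\widetilde M$ such that $x_+-x_--z$ bounds in $\widetilde W$. The intersection number of this cycle with $y$ is zero. Up to sign it equals the intersection number of $z$ with $\partial y$ in $\widehat F\times\mathbb R$. Since $z$ joins representatives of $\partial x$ on opposite sides of $\partial y$, that number is $\pm\partial x\cdot\partial y$.

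**Nilpotent quotients.** Let $\Pi=\pi_1(\widetilde W)$, with lower central series $\Pi\supset\Pi_2\supset\Pi_3\supset\cdots$, and put $Z=(\Pi_2/\Pi_3)\otimes\mathbb Q$. The five-term sequence [St] gives a $t$-equivariant exact sequence
$$H_2(\widetilde W)\to\Lambda^2H\to Z\to0,\tag{7}$$
in which the second map is the commutator. Let $\sum c_j\gamma_j$ be the twisting of Proposition 3.3. Each $\gamma_j$ bounds a subsurface, so it lies in $\Pi_2$. Its class in $Z$ is the image of the bivector of that subsurface. We claim that
$$\Big|\sum_jc_jB(\beta(\gamma_j))\Big|\le2g\qquad\text{for every linear }\beta\colon Z\to\mathbb R.\tag{8}$$

The rationalization of $\Pi/\Pi_3$ is a finite dimensional Lie algebra $\mathfrak n$, a central extension of $H$ by $Z$, with group law $x+y+\frac12[x,y]$. Conjugation by a meridian gives an automorphism $t$ of $\mathfrak n$. The image of $\Pi$ is generated by the $t$-orbits of finitely many elements. Choose a basis of $\mathfrak n$ extending a basis of $Z$. Also choose a linear map $\beta_0\colon Z\to\mathbb Q$ that takes integer values on the $\gamma_j$.

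For every large prime $\ell$, the group law, the maps $t^{\pm1}$, the chosen generators and $\beta_0$ all reduce modulo $\ell$. We obtain a finite $\ell$-group $\mathfrak n_\ell$ and a homomorphism $\pi_1(W)\to\mathfrak n_\ell\rtimes\mathbb Z$. When $n$ is divisible by the order of $t$ on $\mathfrak n_\ell$, this gives a homomorphism $\pi_1(W_n)\to\mathfrak n_\ell$.

Fix $\ell$ and $a\in\mathbb Z$. The reduction of $Z$ is central in $\mathfrak n_\ell$ and has the character $\exp(2\pi ia\beta_0/\ell)$. Induce it to a unitary representation $\rho$ of $\mathfrak n_\ell$, of dimension $d$ say. Then $\rho(\gamma_j)$ is the scalar $\exp(2\pi ia\beta_0(\gamma_j)/\ell)$. For sufficiently divisible $n$, Lemma 4.1 gives
$$\sigma(M_n,\rho)=-2n\sum_jc_jB\big(a\beta_0(\gamma_j)/\ell\big)+O(1).$$

On the other hand, $\rho$ is defined over a discrete valuation ring with residue characteristic $\ell$. Passing to the residue field can only increase twisted Betti numbers. Over that field, a representation of an $\ell$-group is an iterated extension of trivial ones. Hence
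$$\dim H_2(W_n;\rho)\le d\,\dim H_2(W_n;\mathbb F_\ell).$$
By (1) and (6), $|\sigma(M_n,\rho)|\le4gn+O(1)$. Letting $n\to\infty$ proves (8) for $\beta=a\beta_0/\ell$. Such maps are dense and $B$ is continuous, so (8) holds in general.

**Proof of (b) and (c).** Regard $V=\Lambda^2(A/P)$ as a subspace of $\Lambda^2H$. Let $I$ be the image of the first map in (7), and let $E$ be the space of $t$-fixed vectors in $I\cap V$. Since $I$ is finite dimensional, (5) gives
$$\dim E\le\dim\ker\big((t-1)|_I\big)=\dim I/(t-1)I\le2g.$$

The action of $t$ on $V$ has finite order. Let $\operatorname{av}\colon V\to V$ be the averaging map, which sends $I\cap V$ into $E$. If $\beta$ vanishes on $E$, then $\beta\circ\operatorname{av}$ vanishes on $I\cap V$, and so extends to a linear map on $Z=\Lambda^2H/I$. For this extension, the sum in (8) is $\langle D_G,\beta\rangle$. ∎

### 4.3 Comparison to other obstructions

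Controlling twisted homology by reduction modulo $\ell$ goes back to Casson and Gordon [CG2]. It was developed for nonabelian $\ell$-groups by Levine [Le] and by Friedl and Powell [FP]. Signature defects of mapping tori were used to build quasimorphisms in [CHH], and genus bounds from higher-order signatures appear in [Cha].

The bounds used in [HKL, CKP, MP] come from metabelian representations of the knot group, which kill every $\gamma_j$. What makes the next quotient usable here is (5): a surface of genus $g$ imposes at most $2g$ relations on the $t$-invariant bivectors of $A/P$.

## 5. Balanced Forests

In this section $G$ is any forest and $U\subset A$ is a $t$-invariant isotropic subspace. All bivectors are taken in $\Lambda^2(A/U)$, and all divisors in $\mathcal D(\Lambda^2(A/U))$.

### 5.1 Null sets

Call a rational-valued function $r$ on the vertices a *relation* if $\sum r(v)\omega_v=0$. Call a set of vertices *null* if its indicator function is a relation.

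**Lemma 5.1.**

1. *A product of relations is a relation. Hence the nonzero level sets of a relation are null, and null sets are closed under unions, intersections and differences.*
2. *If $S$ is null, then $\prod_{v\in S}\Delta_v(t^{w_v})$ is a square.*
3. *Suppose $\omega_S/w=\pm\omega_{S'}/w'\ne0$, where $w,w'>0$ and the sets are disjoint or nested. Then $w=w'$. If the sets are disjoint, the sign is negative and $S\cup S'$ is null. If they are nested, the sign is positive.*
4. *Suppose $X$ is null, $S\subset X$, and $S'$ either contains $X$ or is disjoint from it. If $\omega_S/w=\pm\omega_{S'}/w'$, then both sides vanish.*

*Proof.* For the first item, let $r$ act on $A_v$ as the scalar $r(v)$. The intersection form identifies the dual of $A/U$ with $U^\perp$. Under this identification, $\sum r(v)\omega_v$ is the form $(a,b)\mapsto(ra)\cdot b$. So
$$r\text{ is a relation}\iff r\,U^\perp\subset U.\tag{9}$$
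Since $U\subset U^\perp$, this condition is closed under products. The indicator of a nonzero level set of $r$ is a polynomial in $r$ without constant term.

For the second item, put $U_S=1_SU^\perp\subset A_S$. It is isotropic by (9). Its orthogonal complement in $A_S$ is $A_S\cap U$, which lies in $U_S$. So $U_S$ is an invariant Lagrangian. Its characteristic polynomial is a product of cyclotomic polynomials, so that of $A_S$ is its square.

For the last two items, consider the relation $r=1_S/w\mp1_{S'}/w'$. In the third item neither set is null. If the sets are disjoint, $r$ must therefore take the same value on both. If $S\subset S'$, then $r$ must vanish on $S$, since otherwise its support $S'$ would be null. In the fourth item, $r1_X$ differs from $1_S/w$ by a multiple of $1_X$, so $S$ is null. ∎

The sets of any two terms are disjoint or nested, so the third item always applies to them.

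### 5.2 The reduction to mirror pairs

Let $X$ be a union of trees $S_v$ whose roots all have the same value $w_v=w$. Call $X$ *balanced* if $X$ is null and $D_X=0$. Say that two terms *match* if they are nonzero and equal up to sign.

**Proposition 5.2.** *If $X$ is balanced and each of its trees is reduced, then its trees can be partitioned into mirror pairs.*

*Proof.* We use induction on the number of vertices. The empty case is trivial.

Suppose $X'\subset X$ is null, and is either a union of trees of $X$ or a set $S_v^-$. By Lemma 5.1(4), no term of a vertex in $X'$ matches a term of a vertex outside it. So $D_{X'}=0$, and $X'$ is balanced.

**Reduction to at most two trees.** Let $v$ be a root of $X$. If $x_v=0$, then $S_v$ is null. Otherwise, since $D_X=0$, some other term matches $x_v$. By Lemma 5.1(3) that term has weight $w$, so it is $x_{v'}$ for another root $v'$, and $S_v\cup S_{v'}$ is null.

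If the null set just found is not all of $X$, then it and its complement are balanced, and we are done by induction. So we may assume that either $X=S_v$, or $X=S_v\cup S_{v'}$ with $x_v=-x_{v'}\ne0$. In the second case, the coefficient of $[x_v]$ in $D_X$ gives
$$p_vq_v=-p_{v'}q_{v'}.\tag{10}$$

**Some root is not a leaf.** Call this root $v$. If $S_v^-$ were null, it would be balanced, and by induction two children of $v$ would have mirror trees. This is excluded, so $y_v\ne0$.

By Lemma 5.1(3), the only other terms of $S_v$ that can match $y_v$ are the $x_u$ for children $u$ of $v$, and a match means $x_u=y_v$. At most one child can match, because matching terms with disjoint sets have opposite signs. So the coefficient of $[y_v]$ in $D_{S_v}$ is
$$-\frac{p_v}{q_v}\qquad\text{or}\qquad-\frac{p_v}{q_v}+\frac1{p_uq_u}.$$
Neither is zero, since $p_v\ge2$ is coprime to $q_v$.

Therefore $X$ has a second tree $S_{v'}$, and one of its terms matches $y_v$. That term has weight $p_vw$, so it is not $x_{v'}$. Its set $S'$ is thus a nonempty subset of $S_{v'}^-$, and its weight is a multiple of $p_{v'}w$. We conclude that $v'$ is not a leaf, that $p_{v'}$ divides $p_v$, and that $S_v^-\cup S'$ is null.

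The same argument applies with $v$ and $v'$ exchanged. So $p_v=p_{v'}$, and $q_v=-q_{v'}$ by (10). Moreover $S_v^-\cup S_{v'}^-$ is a union of two null sets, so it is null and $y_v=-y_{v'}$. The four terms of $v$ and $v'$ now cancel in $D_X$, so $S_v^-\cup S_{v'}^-$ is balanced. By induction its trees form mirror pairs. Neither $S_v^-$ nor $S_{v'}^-$ contains such a pair, so each pair has one tree on each side. Hence $S_{v'}$ is the mirror of $S_v$.

**All roots are leaves.** For a leaf $v$, the polynomial $\Delta_v(t^w)$ is nonconstant and has simple roots. By Lemma 5.1(2), $X$ has two vertices and $\Delta_v=\Delta_{v'}$. The Alexander polynomial determines a torus knot up to mirroring, so $(p_v,|q_v|)=(p_{v'},|q_{v'}|)$. By (10) the two leaves are mirrors. ∎

## 6. Linear Growth of the Four-Genus

### 6.1 Divisors with small values

The next lemma uses a Riesz product, a classical tool from the study of lacunary Fourier series.

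**Lemma 6.1.** *Let $D=\sum c_z[z]\in\mathcal D(Z)$ be nonzero, written with nonzero vectors $z$ that are distinct up to sign. Suppose that $|c_z|\ge\kappa>0$ for each $z$, that $\sum|c_z|\le C$, and that the $z$ span a space of dimension $k$. Then*
$$\sup_\beta|\langle D,\beta\rangle|\ge\frac{\kappa^2k^2}{150\,C}.$$

*Proof.* The function $f(\beta)=\langle D,\beta\rangle$ descends to the torus dual to the lattice generated by the $z$. By (2), the absolute values of its nonconstant Fourier coefficients sum to at most $C/6$.

Choose $k$ independent lines that contain vectors $z$, and let $z_j$ be the shortest such vector on the $j$th line. The Fourier coefficient of $f$ at $\pm z_j$ is then exactly $-c_{z_j}/(2\pi^2)$. Put $\eta=\kappa k/(2C)\le\frac12$ and
$$R(\beta)=\prod_{j=1}^k\Big(1-\eta\operatorname{sgn}(c_{z_j})\cos2\pi\beta(z_j)\Big).$$
Since the $z_j$ are independent, $R$ is a probability density. Its Fourier coefficient at $\pm z_j$ is $-\eta\operatorname{sgn}(c_{z_j})/2$. Its other nonconstant coefficients have absolute value at most $\eta^2/4$. Hence
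$$2\sup|f|\ge\int f\,(R-1)\ge\frac{\eta\kappa k}{2\pi^2}-\frac{\eta^2C}{24}=\Big(\frac1{4\pi^2}-\frac1{96}\Big)\frac{\kappa^2k^2}{C}\ge\frac{\kappa^2k^2}{75\,C}.\qquad∎$$

### 6.2 Proofs of the main theorems

*Proof of Theorem 1.2.* Let $K=K_G$, where $G$ is a reduced forest with $N\geq1$ trees. The Seifert genus of $K_v$ is $p_v\,g(J_v)+(p_v-1)(|q_v|-1)/2$, so only finitely many reduced trees have genus at most $b$. All implied constants below depend only on $b$.

Put $g=g_4(K)$ and $\varepsilon=\sqrt{gN}$. Since $g\le bN$, we have $g=O(\varepsilon)$. It suffices to prove that $N=O(\varepsilon)$. Take $P$ and $E$ from Theorem 4.2. The minimal polynomial of $t$ on $A$ has bounded degree, so by Theorem 4.2(a) the intersection form has rank $O(\varepsilon)$ on $P$.

**Making the divisor vanish.** Consider the image of $D_G$ in $\mathcal D(\Lambda^2(A/P)/E)$. Its coefficients have bounded denominators, and their absolute values sum to $O(N)$. By Theorem 4.2(c) and Lemma 6.1, the vectors with nonzero coefficient span a space of dimension $O(\varepsilon)$. So there is a subspace $E'\supset E$ of dimension $O(\varepsilon)$ such that $D_G$ vanishes in $\mathcal D(\Lambda^2(A/P)/E')$.

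Consider all vectors in $E'$ of the form $z$ or $z\pm z'$, where $z,z'$ are terms. Choose from them a basis of their span. Each basis vector involves at most two trees. Let $P'$ be the sum of $P$ and the spaces $A_T$ for these $O(\varepsilon)$ trees $T$. Then all the vectors considered vanish in $\Lambda^2(A/P')$.

Thus terms that vanish modulo $E'$ also vanish in $\Lambda^2(A/P')$, and terms that agree up to sign modulo $E'$ also agree up to sign there. It follows that
$$D_G=0\quad\text{in }\mathcal D(\Lambda^2(A/P')).\tag{11}$$
The subspace $P'$ is $t$-invariant, and the intersection form still has rank $O(\varepsilon)$ on it. From now on we take all terms in $\Lambda^2(A/P')$.

**Discarding a few trees.** Consider the unions $X$ of at most three trees for which $P'\cap A_X$ is not isotropic. Disjoint unions of this kind give mutually orthogonal symplectic planes in $P'$. So a maximal disjoint family of them has $O(\varepsilon)$ members. Call the trees in this family *bad* and the others *good*.

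If $X$ is a union of at most three good trees, then $U=P'\cap A_X$ is isotropic by maximality. Since $\Lambda^2(A_X/U)$ injects into $\Lambda^2(A/P')$, the results of Section 5 apply to $X$.

Call two trees *adjacent* if a term of one matches a term of the other. By Lemma 5.1(3), matching terms in two different good trees are negatives of each other. So a nonzero vector occurs, up to sign, in at most two good trees. Hence every tree is adjacent to $O(1)$ good trees, and only $O(\varepsilon)$ trees lie within distance two of a bad tree. It remains to show that every tree does.

**Finding a balanced pair.** Suppose the tree $T=S_v$ is not within distance two of a bad tree. If $x_v=0$, put $X=T$. Otherwise (11) gives another term matching $x_v$, and it lies in a good tree. By Lemma 5.1(3) it has weight one, so it belongs to the root of another tree $T'$, and $T\cup T'$ is null. In this case put $X=T\cup T'$.

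In both cases $X$ is null, and every tree adjacent to $X$ is good. Apply Lemma 5.1(4) to the union of $X$ with any one such tree. It shows that no term of $X$ matches a term outside $X$. So (11) gives $D_X=0$, and $X$ is balanced. By Proposition 5.2, $X$ consists of two mirror trees. This contradicts the assumption that $G$ is reduced. ∎

*Proof of Theorem 1.1.* If $K$ is not ribbon, Lemma 2.2 shows that it is concordant to $K_G$ for a nonempty reduced forest $G$. No tree is its own mirror, so a disjoint union of $N$ copies of $G$ is again reduced. Apply Theorem 1.2. ∎

## 7. An Iterated Example

### 7.1 The divisor

Let $J$ be the right-handed trefoil, and for $p\ge2$ let
$$K_p=J_{p,1}\ \#\ (-J)_{p,1}=J_{p,1}\ \#\ {-(J_{p,-1})}.$$
This knot is algebraically slice. Litherland's satellite formula [Lit2] gives $J_{p,1}$ and $J_{p,-1}$ the same Casson–Gordon invariants.

The forest of $\#^NK_p$ has $2N$ trees. Each has a root labeled $(p,1)$ and a single leaf $u$ labeled $(2,\pm3)$. The roots contribute no homology, so
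$$D_G=\sum_u\Big(\frac1p\,[\omega_u]+\Big(\pm\frac16-p\Big)\Big[\frac{\omega_u}{p}\Big]\Big).$$

### 7.2 Analysis of the knot

The total coefficient has the same sign for every tree. So averaging can replace Lemma 6.1, and we get an explicit constant.

**Proposition 7.1.** *For all $p\ge2$ and $N\ge1$, we have $g_4(\#^NK_p)\ge N/12$.*

*Proof.* Let $g=g_4(\#^NK_p)$, and take $P$ and $E$ from Theorem 4.2. Let $m$ be the number of leaves with $\omega_u\notin E$. The function $B$ has mean $1/6$, so averaging Theorem 4.2(c) over $\beta$ gives
$$\frac m6\Big(p-\frac1p-\frac16\Big)\le2g.$$
Hence $m\le9g$.

The remaining $\omega_u$ lie in $E$, so they are spanned by at most $2g$ of them. Add to $P$ the spaces $A_u$ for those leaves and for the first $m$ leaves, and call the result $P'$. Every $\omega_u$ vanishes in $\Lambda^2(A/P')$. So the orthogonal complement of $P'\cap A_u$ in $A_u$ is isotropic. But $A_u$ is an orthogonal sum of distinct cyclotomic fields, so it has no nonzero invariant isotropic subspace. Thus $P'=A$.

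Now restrict to the primary summand for one irreducible factor of $t^{2p}-t^p+1$, and count dimensions over the corresponding field. There $A$ has dimension $2N$ and $P$ has codimension at most $m+2g$. By Theorem 4.2(a),
$$2g\ge\dim P-\dim P^\perp\ge2N-2(m+2g).$$
Therefore $N\le m+3g\le12g$. ∎
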